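\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\f}{\mathrm{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\OP}{O_{\P}}
\newcommand{\oP}{o_{\P}}

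\begin{document}
\title{Exact fractal dimension of the central eigenvectors\\ of random Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the eigenvectors of an $N\times N$ random symmetric Toeplitz matrix in the Fourier basis. For Gaussian entries, we show that among the order $\sqrt N$ eigenvalues nearest to zero, all but a vanishing proportion have an eigenvector of dimension exactly $1/2$. Its mass is carried by $N^{1/2+o(1)}$ frequencies, its entropy is $(\frac12+o(1))\log N$, and a typical frequency has mass $N^{-3/2+o(1)}$. This proves, at the center of the spectrum, the value predicted by Bogomolny and Giraud. Furthermore, on mesoscopic scales the exponent $1/2$ is the same for all entry distributions with more than two moments. In particular, the localization conjecture of Sen and Vir\'ag fails for every such distribution.
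\end{abstract}

\section{Introduction}

A symmetric Toeplitz matrix with independent entries in its first row is among the simplest random matrices that are not of mean-field type. Its eigenvalues have been studied since Bai \cite{Bai} asked for their limiting distribution. The limit was shown to exist in \cite{BDJ,HM} and to have a bounded density in \cite{SV1}. The asymptotics of the largest eigenvalue were found in \cite{SV2}, and the limiting distribution for heavy-tailed entries in \cite{BS}. The eigenvectors are far less understood.

The natural basis for them is the Fourier basis, in which the matrix takes the form $PDP$. Here $D$ is a random diagonal matrix and $P$ is a projection whose entries decay like the inverse of the distance to the diagonal. Sen and Vir\'ag \cite[Conjecture 2]{SV2} conjectured, both for Gaussian entries and under general moment conditions, that with high probability each eigenvector of $PDP$ has almost all of its mass on $N^{o(1)}$ coordinates. In physics, on the other hand, this rate of decay is regarded as critical for the Anderson transition in one dimension \cite{Lev,EM}. Critical eigenvectors are expected to be fractal, with entropy $D_1\log N$ for an \emph{information dimension} $D_1\in(0,1)$.

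Bogomolny \cite{Bog} observed fractal eigenvectors numerically for Toeplitz matrices, and left the precise values of their dimensions open. Bogomolny and Giraud \cite{BG2} argued heuristically that each of the two parity classes of eigenvalues has level compressibility $\chi=1/2$. Together with their conjectured relation $\chi+D_1=1$ \cite{BG1}, this predicts $D_1=1/2$. Fractal exponents of eigenfunctions have been computed rigorously for some other systems, such as billiards with a point scatterer \cite{KU}. To our knowledge, none has been determined for Toeplitz matrices.

In this article, we prove that $D_1=1/2$ at the center of the spectrum. As in Biswas and Sen \cite{BS}, $PDP$ can be viewed locally as a one-dimensional ergodic operator, so that shifting the random sequence merely shifts the operator. One step of our proof resembles a piecewise version of this covariance. An off-diagonal entry of the inverse matrix is a ratio of two determinants, and the numerator is obtained by deleting two terms of the random sequence. We show that the gaps can be closed by shifting the stretch between them, at the cost of a bounded factor. At energy zero, the result is a copy of the original model. The model is therefore self-dual, somewhat as in Dykhne's computation of the conductivity of a random planar mixture \cite{Dyk}, and this fixes the exponent. Deleting terms at several scales shows that the exponent is deterministic.

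We now set up the model. Let $(a_k)_{k\ge0}$ be independent real random variables with mean zero and variance one, let $[N]=\{0,\dots,N-1\}$, and put
\[
T_N=(2N)^{-1/2}(a_{|k-l|})_{k,l\in[N]}.
\]
Let $(\psi_j)_{j\in[N]}$ be an orthonormal basis of eigenvectors, with eigenvalues $\lambda_j$. For $k\in\Z/2N\Z$, define
\[
\hat\psi(k)=\frac1{\sqrt{2N}}\sum_{l\in[N]}\psi(l)e^{-\pi ikl/N},\qquad w_j(k)=|\hat\psi_j(k)|^2 .
\]
The $\hat\psi_j$ are the eigenvectors of $PDP$ in the range of $P$, and each $w_j$ is a probability distribution on the frequencies. We write $X=\OP(u)$ if $\lim_{t\to\infty}\limsup_N\P(|X|>tu)=0$, and $X=\oP(u)$ if $X/u\to0$ in probability. We say that $X$ is \emph{of order $u$} if $X/u$ and $u/X$ are both $\OP(1)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let the $a_k$ be standard Gaussian, and fix $K>0$. The set $\Lambda_N=\{j:|\lambda_j|\le KN^{-1/2}\}$ has cardinality of order $\sqrt N$. Given $T_N$, choose $j$ uniformly from $\Lambda_N$, then a frequency $k$ with law $w_j$, and independently a uniform frequency $l$. As $N\to\infty$, the following statements hold.
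\begin{enumerate}
\item[(a)] $w_j(k)=N^{-1/2+\oP(1)}$, and $-\sum_s w_j(s)\log w_j(s)=(\frac12+\oP(1))\log N$.
\item[(b)] For each $\tau\in(0,1)$, we have $w_j([k-N^\tau,k+N^\tau])=(N^\tau/N)^{1/2+\oP(1)}$.
\item[(c)] $w_j(l)=N^{-3/2+\oP(1)}$.
\end{enumerate}
\end{theorem}

Part (b) says that the dimension is $1/2$ on all intermediate scales as well. The exponents in (a) and (c) add up to $2$, as required by the symmetry of the multifractal spectrum expected in physics \cite{EM}.

The next theorem shows that the exponent is universal on mesoscopic scales. For $\eta>0$, the mass that the frequency $k$ receives from the eigenvalues within about $\eta$ of zero is
\[
Y_k=\sum_{j\in[N]}\frac{\eta^2}{\lambda_j^2+\eta^2}\,w_j(k).
\]
If this mass were spread evenly, each $Y_k$ would be of order $\eta$. If the eigenvectors lived on boundedly many frequencies, it would be carried by those $k$ for which $Y_k$ is of order one.

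\begin{theorem}\label{thm:univ}
Assume that $\sup_k\E|a_k|^{2+\kappa}<\infty$ for some $\kappa\in(0,1]$. Let $\eta=\eta_N\to0$ with $\eta\ge N^{-\kappa/14}$. Then
\begin{enumerate}
\item[(a)] $\sum_kY_k$ is of order $N\eta$;
\item[(b)] for every $\varepsilon>0$, we have $\E\sum_kY_k\1\{Y_k\notin[\eta^{1/2+\varepsilon},\eta^{1/2-\varepsilon}]\}=o(N\eta)$.
\end{enumerate}
\end{theorem}

This moment assumption is the one made in \cite{SV2}. It follows that the localization conjecture fails for each entry distribution considered there.

\begin{cor}\label{cor}
Under the same moment assumption, fix $\delta>0$. With probability tending to one, at least $N^{1-\kappa/13}$ of the distributions $w_j$ give mass at most $\delta$ to every set of at most $N^{\kappa/30}$ frequencies.
\end{cor}

Our results are confined to the center of the spectrum. The duality uses that the entries of $D-E$ have symmetric laws. On a stretch of $m$ sites this holds, up to a bounded change of measure, only when $|E|=O(m^{-1/2})$. We do not determine the dimension at a fixed energy $E\ne0$, and we do not claim that it equals $1/2$ there. Extending Theorem \ref{thm:main} to non-Gaussian entries also remains open.

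Throughout, $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_\f$ is the Frobenius norm, and $\|\cdot\|_1$ is the trace norm. The standard basis vectors are $e_k$. A sequence is identified with the corresponding diagonal matrix.

\section{Roadmap for the proof of Theorem \ref{thm:main}}

\subsection{Connection between Toeplitz and Loewner matrices}

Until Section \ref{sec:lind}, the entries are Gaussian and we give $a_0$ variance $2$. This is harmless, since the $N(0,1)$ density is at most $\sqrt2$ times the $N(0,2)$ density. As in \cite[Section 1.1]{SV2}, take an independent copy $a_N$ of $a_0$ and put
\[
d_k=\frac1{\sqrt{2N}}\Bigl(a_0+(-1)^ka_N+2\sum_{l=1}^{N-1}a_l\cos(l\theta_k)\Bigr),\qquad\theta_k=\frac{\pi k}N .
\]
Then $d_0,\dots,d_N$ are independent centered Gaussians. Their variance is $1$, except that $d_0$ and $d_N$ have variance $2$. Moreover, $d_{2N-k}=d_k$ and
\[
\langle\psi,T_N\psi\rangle=\sum_{k\in[2N]}d_k|\hat\psi(k)|^2 .
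\]

The spectrum of $T_N$ is almost surely simple, because its discriminant does not vanish for a tridiagonal Toeplitz matrix. Each eigenvector therefore lies in one of the two \emph{sectors} $\{\psi:\psi(N-1-l)=\pm\psi(l)\}$. Fix a sector, and let $n$ be its dimension. Its elements are described by
\[
e^{i(N-1)\theta/2}\sum_l\psi(l)e^{-il\theta}=c(\theta)\,p(\cos\theta),
\]
where $p$ is a real polynomial of degree less than $n$. Here $c(\theta)$ is $1$ or $i\sin\theta$ if $N$ is odd, and $\cos(\theta/2)$ or $i\sin(\theta/2)$ if $N$ is even. In all four cases, the set $\cX=\{0\le k\le N:c(\theta_k)\ne0\}$ has $2n$ elements. Define
\[
x_k=-N\cos\theta_k,\qquad Q(x)=\prod_{k\in\cX}(x-x_k),\qquad F=\bigl(x_k^r\,|Q'(x_k)|^{-1/2}\bigr)_{k\in\cX,\,r\in[n]},
\]
and let $\cV\subset\R^\cX$ be the column space of $F$.

Put $\nu_k=2$ for $0<k<N$ and $\nu_0=\nu_N=1$. For the full set of Chebyshev nodes $x_0,\dots,x_N$, the weights $1/|Q'(x_k)|$ are proportional to $\nu_k$. Omitting an endpoint multiplies them by a multiple of $1\pm\cos\theta_k$. Hence $1/|Q'(x_k)|$ is proportional to $\nu_k|c(\theta_k)|^2$. We obtain an isometry $\psi\mapsto v$ from the sector onto $\cV$ such that
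\begin{equation}\label{eq:iso}
v_k^2=\nu_k|\hat\psi(k)|^2,\qquad\langle\psi,T_N\psi\rangle=\langle v,Dv\rangle,\qquad D=\diag(d_k)_{k\in\cX}.
\end{equation}

The signs $\sigma_k$ of $Q'(x_k)$ alternate. They split $\cX$ into two \emph{classes}, $A=\{\sigma_k=1\}$ and $B=\{\sigma_k=-1\}$. We call $y_k=\sigma_kd_k$ the \emph{data}, and put
\[
M=F^\top DF=\Bigl(\sum_{k\in\cX}\frac{y_kx_k^{r+r'}}{Q'(x_k)}\Bigr)_{r,r'\in[n]},\qquad G=FM^{-1}F^\top .
\]
Thus $G$ is the inverse of the compression of $D$ to $\cV$. It does not change if the columns of $F$ are replaced by another basis of $\cV$.

We have $\sum_kp(x_k)^2/Q'(x_k)=0$ whenever $\deg p<n$. So every $v\in\cV$ satisfies $\|v_A\|=\|v_B\|$, and $\cV=\{v:v_B=U^\top v_A\}$ for an orthogonal matrix $U$. Factor $Q=Q_AQ_B$ according to the classes. Lagrange interpolation gives
\begin{equation}\label{eq:U}
U_{kl}=\frac{\alpha_k\alpha_l}{x_k-x_l},\qquad\alpha_k^2=\Bigl|\frac{Q_B(x_k)}{Q_A'(x_k)}\Bigr|,\quad\alpha_l^2=\Bigl|\frac{Q_A(x_l)}{Q_B'(x_l)}\Bigr|\qquad(k\in A,\ l\in B),
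\end{equation}
for suitable signs of the $\alpha$'s. In the coordinates $u=\sqrt2\,v_A$, the restriction of $T_N$ to the sector is $H/2$, where
\begin{equation}\label{eq:H}
H=D_A+UD_BU^\top,\qquad G_{AA}=H^{-1},\qquad G_{BA}=U^\top H^{-1}.
\end{equation}
Replacing $d$ by $d-E$ replaces $H$ by $H-2E$. With $X=\diag(x_k)$, the matrix $X_AU-UX_B$ has rank one, and therefore
\begin{equation}\label{eq:rank}
\operatorname{rank}\,[X_A,H]\le2 .
\end{equation}
The two classes may be exchanged in these formulas. When an index is under discussion, $H$ denotes the matrix of its class.

Finally, introduce the Loewner matrix \cite{Low} and the Cauchy matrix
\[
\cL=\Bigl(\frac{y_k-y_l}{x_k-x_l}\Bigr)_{k\in A,\,l\in B},\qquad\cC=\Bigl(\frac1{x_k-x_l}\Bigr)_{k\in A,\,l\in B}.
\]
Since $HU=\alpha_A\cL\alpha_B$ and $U=\alpha_A\cC\alpha_B$, we have
\begin{equation}\label{eq:L}
\cL^{-1}=\alpha_BG_{BA}\alpha_A,\qquad\cC^{-1}=\alpha_BU^\top\alpha_A,\qquad|\det H|=|\det\cL|/|\det\cC| .
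\end{equation}

\subsection{Deletion of nodes and averaging over the data}

Fix a small $\varepsilon_0>0$, and call $[\varepsilon_0N,(1-\varepsilon_0)N]$ the \emph{bulk}. Constants may depend on $\varepsilon_0$. As $\varepsilon_0$ is arbitrary, we enlarge the bulk slightly when needed. If $s$ is in the bulk, then
\begin{equation}\label{eq:spacing}
|x_k-x_s|\asymp|k-s|\qquad\text{for all }k\in\cX .
\end{equation}

The letters $S,S'$ denote sets of bulk indices of even cardinality at most $12$. The objects $Q,\sigma,F,\dots,\cC$ above make sense for the nodes in $\cX\setminus S$. We build them from the \emph{same data} $y$, so that the signs $\sigma_k$, and with them $d_k=\sigma_ky_k$, are recomputed. We write $G^S$, $\cL_S$, $\cC_S$ for the resulting matrices, and
\[
Z(S)=Z(S;y)=\log|\det\cL_S| .
\]
All determinants that we divide by are nonzero polynomials in $y$.

The data are \emph{admissible} if they are independent Gaussians with variances in $[1,2]$ and means bounded by a fixed constant. Estimates with $\OP$ and $\oP$ are asserted along every sequence of admissible laws and indices with $N\to\infty$, and with $m\to\infty$ when a length $m$ is present. They are thus uniform in these choices.

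We recall some standard facts on averaging; see \cite{AW}. Let $\mathsf H=\diag(d_k)+\mathsf B$, where the $d_k$ are independent with densities $p_k$, and $\mathsf B$ is real symmetric and independent of them. Let $\mathsf H^{(s)}$ be the minor without the index $s$, and let $g$ be the off-diagonal part of column $s$. Then
\begin{equation}\label{eq:schur}
(\mathsf H-z)^{-1}e_s=\frac{\phi_s(z)}{d_s-\Sigma_s(z)},
\end{equation}
where
\[
\phi_s(z)=e_s-(\mathsf H^{(s)}-z)^{-1}g,\qquad\Sigma_s(z)=z-\mathsf B_{ss}+g^\top(\mathsf H^{(s)}-z)^{-1}g
\]
do not depend on $d_s$. We have $\Sigma_s'(\lambda)=\|\phi_s(\lambda)\|^2$ for real $\lambda$, and $\im\Sigma_s(i\eta)=\eta\|\phi_s(i\eta)\|^2$. For almost every $d_s$, the normalized eigenpairs $(\lambda,u)$ with $u_s\ne0$ are given by $\Sigma_s(\lambda)=d_s$ and $u/u_s=\phi_s(\lambda)$. A change of variables gives
\begin{equation}\label{eq:avg}
\E\sum_{(\lambda,u)}u_s^2\,f(\lambda,u/u_s)=\E\int p_s(\Sigma_s(\lambda))\,f(\lambda,\phi_s(\lambda))\,d\lambda
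\end{equation}
for every $f\ge0$, which may also depend on the variables other than $d_s$.

Summing over $s$ gives Wegner's estimate: the expected number of eigenvalues in an interval is at most its length times $\sum_k\|p_k\|_\infty$. If $\Pi$ is the projection onto $\cV$, then $G=\lim_{t\to\infty}(D+t(1-\Pi))^{-1}$. We apply Wegner's estimate to $\beta^{-1}(D+t(1-\Pi))\beta^{-1}$ and pass to the limit. For any deterministic weights $\beta_k\ge0$ and any $S$, this gives
\begin{equation}\label{eq:wegner}
\P(\|\beta G^S\beta\|>u)\le Cu^{-1}\sum_k\beta_k^2 .
\end{equation}
In particular, every entry of $G^S$ is $\OP(1)$.

\subsection{Proof of Theorem \ref{thm:main}}

The proof has three steps. In the first, we show that closing the gaps left by deleted nodes changes the determinant by a bounded factor.

\begin{prop}\label{prop:stab}
For admissible data, the following statements hold.
\begin{enumerate}
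\item[(a)] Let $|S|=|S'|$, let $\pi:\cX\setminus S\to\cX\setminus S'$ be the increasing bijection, and put $y'_{\pi(k)}=y_k$. Then $Z(S';y')=Z(S;y)+\OP(1)$.
\item[(b)] If the bulk indices $s,t$ are neighbors in $\cX\setminus S$, then $Z(S\cup\{s,t\})=Z(S)+\OP(1)$.
\item[(c)] For any distinct bulk indices $s,t\notin S$,
\[
Z(S\cup\{s,t\})-Z(S)=\log|G^S_{st}|+\tfrac12\log|s-t|+O(1).
\]
\item[(d)] For $s$ in the bulk, $1/G_{s,s+1}$ and $1/G_{ss}$ are $\OP(1)$.
\end{enumerate}
\end{prop}

The second step compares an entry of $G$ with the norms of two columns. A \emph{progression of length $m$} is a set $I=\{s_0,s_0+2,\dots,s_0+2m\}$ in the bulk. It lies in one class. Given $I$, we put $r_s=\|\1_IGe_s\|$.

\begin{prop}\label{prop:comp}
Let the data be admissible, let $I$ be a progression of length $m$, and let $J\supset I$ be an interval of $\cX$. For distinct $s,t\in I$,
\begin{enumerate}
\item[(a)] $\|\1_JGe_s\|\,\|\1_JGe_t\|\le\OP(|J|\log|J|)\,|G_{st}|$;
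\item[(b)] $|s-t|\,|G_{st}|\le\OP(\log^3m)\,r_sr_t$.
\end{enumerate}
\end{prop}

The last step identifies the exponent.

\begin{prop}\label{prop:exp}
Let $I$ be a progression of length $m$ with endpoints $s,t$, and let $J\supset I$ be an interval of $\cX$ with $|J|=O(m)$. Replace the symbol $d$ of $T_N$ by $d-E$, where $|E|=O(m^{-1/2})$. Then
\[
r_s^2=m^{1/2+\oP(1)},\qquad\|\1_JGe_s\|^2=m^{1/2+\oP(1)},\qquad|G_{st}|=m^{-1/2+\oP(1)}.
\]
\end{prop}

We also need a lower bound on the number of eigenvalues. For a subset $I$ of one class, put $H_I=(G_{II})^{-1}$. This is a Schur complement of $H$. It is therefore the sum of $\diag(d_k)_{k\in I}$ and a matrix independent of $(d_k)_{k\in I}$.

\begin{lemma}\label{lem:count}
Let the data be admissible, and suppose that at least half of $I$ lies in the bulk. For $0<\eta\le1$, let $\cN$ be the number of eigenvalues of $H_I$ in $[-\eta,\eta]$. Then $|I|\eta/(\cN+2)=\OP(1)$.
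\end{lemma}

\begin{proof}
The matrix $(H_I-\lambda)^{-1}$ is $G_{II}$ for the symbol $d-\lambda\1_I$. By Proposition \ref{prop:stab}(d) and \eqref{eq:schur}, we have $\Sigma_s(\lambda)=\OP(1)$ for bulk $s$ and $|\lambda|\le1$. Given $\varepsilon>0$, there is thus $c>0$ such that $\P(p_s(\Sigma_s(\lambda))<c)\le\varepsilon$ for all these $s,\lambda$ and all large $N$.

Let $\cN^{(s)}$ be the corresponding count for the minor without $s$. It is independent of $d_s$, and $|\cN-\cN^{(s)}|\le1$ by interlacing. For $r\ge0$, formula \eqref{eq:avg} gives
\begin{align*}
r+2\ge\E\bigl[\cN\1\{\cN\le r+2\}\bigr]
&\ge\sum_{s\in I}\int_{-\eta}^\eta\E\bigl[\1\{\cN^{(s)}\le r+1\}\,p_s(\Sigma_s(\lambda))\bigr]d\lambda\\
&\ge c|I|\eta\,\bigl(\P(\cN\le r)-\varepsilon\bigr).
\end{align*}
Hence $\P(\cN+2\le c\varepsilon|I|\eta)\le2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Wegner's estimate and Lemma \ref{lem:count}, with $I$ a whole class, show that $|\Lambda_N|$ is of order $\sqrt N$.

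Since $w_j(-k)=w_j(k)$, we may take $k,l\in[0,N]$. Each parity has $w_j$-mass $1/2$, and (c) does not involve $k$. In proving (c), we may therefore impose $k\equiv l\pmod 2$. At a cost $O(\varepsilon_0)$ in probability, we may also assume that $l$ is in the bulk and that $|k-l|\ge\varepsilon_0N$.

Fix $\varepsilon>0$ and one of the three exponents asserted for $w_j$. Call $(j,s)$ \emph{bad} if this exponent is missed by more than $\varepsilon$ when $k=s$. For (c), we fix $l$ and count only those $s$ that meet the restrictions above. As $|\Lambda_N|$ is of order $\sqrt N$, it suffices to prove that
\begin{equation}\label{eq:bad}
\E\sum_{j\in\Lambda_N}\sum_{s=0}^Nw_j(s)\1\{(j,s)\text{ is bad}\}\le(C_K\varepsilon_0+o(1))\sqrt N,
\end{equation}
with $C_K$ independent of $\varepsilon_0$. We treat the two sectors separately. Let $G^E$ be the matrix $G$ for the symbol $d-E$. By \eqref{eq:iso}, \eqref{eq:H} and \eqref{eq:avg}, the term of index $s$ is at most a universal constant times
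\[
\int_{|E|\le K/\sqrt N}\P(\text{the profile }w^E\text{ is bad at }s)\,dE,\qquad w^E(t)=\frac{(G^E_{ts})^2}{\nu_t\|G^Ee_s\|^2}.
\]
The indices outside the bulk contribute at most $C_K\varepsilon_0\sqrt N$.

For $s$ in the bulk, Proposition \ref{prop:exp} with $m\asymp N$ and $J=\cX$ gives $\|G^Ee_s\|^2=N^{1/2+\oP(1)}$. By \eqref{eq:wegner} and Propositions \ref{prop:stab}(d) and \ref{prop:exp}, the three numerators satisfy
\[
(G^E_{ss})^2=N^{\oP(1)},\qquad\sum_{|t-s|\le N^\tau}(G^E_{ts})^2=N^{\tau/2+\oP(1)},\qquad(G^E_{ls})^2=N^{-1+\oP(1)}.
\]
So the integrand tends to zero uniformly, and \eqref{eq:bad} follows.

Finally, the entropy of $w_j$ is the conditional expectation of $-\log w_j(k)$ given $T_N$ and $j$. Since $\P(-\log w_j(k)>\log(2N)+t)\le e^{-t}$, the convergence of $-\log w_j(k)/\log N$ holds in $L^1$. This proves the second statement in (a).
\end{proof}

\subsection{Organization of the paper}
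Sections \ref{sec:stab}, \ref{sec:comp} and \ref{sec:exp} contain the proofs of Propositions \ref{prop:stab}, \ref{prop:comp} and \ref{prop:exp}, in that order. Theorem \ref{thm:univ} and Corollary \ref{cor} are proved in Section \ref{sec:univ}.

\section{Stability of the determinant under piecewise shifts}\label{sec:stab}

In this section, we prove Proposition \ref{prop:stab}. We first bound the factors in \eqref{eq:U}.

\begin{lemma}\label{lem:alpha}
For the nodes in $\cX\setminus S$, we have $\max_k|\alpha_k|\le C$.
\end{lemma}

\begin{proof}
Let $\delta_1<\dots<\delta_r$ be the distances from $x_k$ to the nodes on its right, and $\delta'_1<\dots<\delta'_{r'}$ the distances to those on its left. Then $r+r'$ is odd, and
\[
\log\alpha_k^2=\sum_{j=1}^r(-1)^{j-1}\log\delta_j+\sum_{j=1}^{r'}(-1)^{j-1}\log\delta'_j .
\]
If $r\ge1$, the first sum equals
\[
\frac12\log\delta_1+\frac{(-1)^{r-1}}2\log\delta_r-\frac12\sum_{j<r}(-1)^{j-1}\log\frac{\delta_{j+1}}{\delta_j}.
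\]
Consecutive gaps between nodes have bounded ratio, so the terms $\log(\delta_{j+1}/\delta_j)$ are bounded. The function $\log|\cos\theta-\cos\theta_k|$ is concave on each side of $\theta_k$, so these terms decrease along each run of undeleted indices. There are at most $13$ runs, and hence the last alternating sum is $O(1)$. The same holds on the left.

If $k$ is not the first or last node, we conclude that $\alpha_k^4\asymp\delta_1\delta_1'(\delta_r/\delta'_{r'})^{\pm1}$. With $k_*=\min(k,N-k)$, we have $\delta_1,\delta_1'\le Ck_*/N$ and $ck_*^2/N\le\delta_r,\delta'_{r'}\le2N$. This gives the bound. For the first node, $\alpha_k^4\asymp\delta_1\delta_r\le C$, and similarly for the last.
\end{proof}

We next need a weak-type inequality. For finitely many real $\lambda_j$ and vectors $c_j$ in a Euclidean space,
\begin{equation}\label{eq:weak}
\mathrm{Leb}\Bigl\{t\in\R:\Bigl\|\sum_j\frac{c_j}{t-\lambda_j}\Bigr\|>u\Bigr\}\le\frac Cu\sum_j\|c_j\| .
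\end{equation}
For scalars, this is the inequality of Boole and Loomis \cite{Loo}. For vectors, apply the scalar case to $\langle\xi,c_j\rangle$ with a standard Gaussian vector $\xi$, and average, using $\P(|\langle\xi,v\rangle|\ge\|v\|/2)\ge1/2$. The use of such bounds for Green's functions follows \cite{AENSS}.

\begin{lemma}\label{lem:tight}
Let $S_*$ be a nonempty set of at most $24$ bulk indices, and put $\rho_k=1+\operatorname{dist}(k,S_*)$. Let $V_1,V_2$ be deterministic real matrices of the same size, with rows indexed by $\cX\setminus S$, such that $\|\rho^{1/3}V_1\|_\f$ and $\|\rho^{1/3}V_2\|_\f$ are $O(1)$. For admissible data and $p,q\in\{0,1\}$, the matrix $\Gamma=V_2^\top D^pG^SD^qV_1$ satisfies $\|\Gamma\|_\f+|\tr\Gamma|=\OP(1)$.
\end{lemma}

\begin{proof}
Let $h_k=\rho_k^{-2/3}$, so that $\sum_kh_k^2\asymp1$. By Gaussian regression, $d=d^\perp+\gamma h$, where $\gamma$ is a centered Gaussian variable of variance $\asymp1$, independent of $d^\perp$, and $\E(d_k^\perp)^2\le C$. Choose a basis matrix $F$ of $\cV$ with $F^\top hF=1$. Then $\Omega=h^{1/2}F$ is an isometry, and
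\[
G^S=h^{-1/2}\Omega\,(F^\top D^\perp F+\gamma)^{-1}\Omega^\top h^{-1/2}.
\]
Expand the two factors $D=D^\perp+\gamma h$ in $\Gamma$. Up to powers of $\gamma$, each term is $\tilde V_2^\top G^S\tilde V_1$, where $\tilde V_1,\tilde V_2$ depend only on $d^\perp$ and satisfy $\E\|h^{-1/2}\tilde V_1\|_\f^2,\ \E\|h^{-1/2}\tilde V_2\|_\f^2\le C$. By the spectral theorem, this term has the form $\sum_jc_j/(\gamma-\lambda_j)$ with matrices $c_j$ of rank at most one. By Cauchy--Schwarz,
\[
\sum_j|\tr c_j|\le\sum_j\|c_j\|_\f\le\|h^{-1/2}\tilde V_1\|_\f\,\|h^{-1/2}\tilde V_2\|_\f .
\]
Now apply \eqref{eq:weak} conditionally on $d^\perp$.
\end{proof}

\subsection{Proof of parts (a) and (b)}

\subsubsection{Proof of part (a)}
We may assume that $S\ne S'$, and we take $S_*=S\cup S'$. Identify $\cX\setminus S'$ with $\cX\setminus S$ through $\pi$, which preserves the classes. Write $\cL,\cC$ for the matrices of $(S,y)$, and $\cL',\cC'$ for those of $(S',y')$.

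The displacement $r(k)=\pi(k)-k$ is at most $12$ in absolute value. It vanishes outside the bulk, and it changes only within distance $12$ of $S_*$. We have $x_{\pi(k)}=\varphi_{r(k)}(x_k)$, where
\[
\varphi_r(x)=x\cos(\pi r/N)+\sqrt{N^2-x^2}\,\sin(\pi r/N).
\]
In the bulk, the $j$th derivative of $\varphi_r(x)-x$ is $O(N^{-j})$ for $0\le j\le3$. Put $\Theta=\diag(\varphi'_{r(k)}(x_k))_{k\in A}$, so that $\det\Theta\asymp1$. Let $W=\Theta\cC'-\cC$, that is,
\[
W_{kl}=\frac{\varphi'_{r(k)}(x_k)}{\varphi_{r(k)}(x_k)-\varphi_{r(l)}(x_l)}-\frac1{x_k-x_l}.
\]
If $k^+$ is the successor of $k$ in $A$, we claim that
\begin{equation}\label{eq:W}
|W_{kl}|\le\frac C{(\rho_k+\rho_l)^2},\qquad|W_{k^+l}-W_{kl}|\le\frac C{\rho_k(\rho_k+\rho_l)^2}.
\end{equation}
For $\rho_k\le100$, the second bound follows from the first. For $\rho_k>100$, we have $k^+=k+2$ and $r(k^+)=r(k)$, so it suffices to bound the derivative of the formula in $x_k$. There are three cases.
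\begin{itemize}
\item If $r(k)=r(l)=0$, the formula vanishes identically.
\item If $r(k)=r(l)=r\ne0$, it is the derivative at $x=x_k$ of $\log\int_0^1\varphi_r'(x_l+t(x-x_l))\,dt$. It is therefore $O(N^{-2})$, with derivative $O(N^{-3})$.
\item If $r(k)\ne r(l)$, a point of $S_*$ lies within distance $12$ of the segment from $k$ to $l$. Then $|k-l|\ge c(\rho_k+\rho_l)$. By \eqref{eq:spacing}, both denominators have size $\asymp|k-l|$, and they differ by $O(1)$. As $|k-l|\le N$, the formula is $O(|k-l|^{-2})$, with derivative $O(|k-l|^{-3})$.
\end{itemize}
This proves \eqref{eq:W}.

Next, split the indices into maximal intervals on which $2^p\le\rho<2^{p+1}$. For each $p\ge0$ there are $O(1)$ such intervals, of length $O(2^p)$. Consider a block of $W$ with levels $p$ and $q$, and put $b=4^{-\max(p,q)}$. Subtract its first row from all its rows. The subtracted matrix has rank at most one and trace norm $O(2^{(p+q)/2}b)$. The remainder is the product of a triangular matrix of ones and the matrix of row differences. Their Frobenius norms are $O(2^p)$ and $O(2^{-p}2^{(p+q)/2}b)$. Summing over the blocks,
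\[
\|\rho^{1/3}W\rho^{1/3}\|_1\le C\sum_{p,q\ge0}2^{5(p+q)/6}\,4^{-\max(p,q)}\le C .
\]
We can therefore write $W=W_1W_2^\top$ with $\|\rho^{1/3}W_1\|_\f,\ \|\rho^{1/3}W_2\|_\f\le C$.

Now $\Theta\cL'-\cL=D_AW+WD_B$. By \eqref{eq:L},
\[
\frac{\det(\Theta\cL')}{\det\cL}=\det(1+\Gamma),\qquad
\Gamma=\begin{pmatrix}W_2&D_BW_2\end{pmatrix}^{\!\top}\alpha_BG^S_{BA}\alpha_A\begin{pmatrix}D_AW_1&W_1\end{pmatrix}.
\]
By Lemma \ref{lem:alpha}, each of the four blocks of $\Gamma$ is covered by Lemma \ref{lem:tight}. Applying $t\le e^{t-1}$ to the eigenvalues of $(1+\Gamma)^\top(1+\Gamma)$, we get
\[
|\det(1+\Gamma)|\le\exp\bigl(\tr\Gamma+\tfrac12\|\Gamma\|_\f^2\bigr)=\OP(1).
\]
Thus $\det\cL'/\det\cL=\OP(1)$. The data $y'$ are admissible too, so the reciprocal is $\OP(1)$ by symmetry. This proves (a).

In the same way, $|\det(\Theta\cC')/\det\cC|\le\exp(\|\cC^{-1}\|\,\|W\|_1)\le C$. Hence $|\det\cC_{S'}|\asymp|\det\cC_S|$.

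\subsubsection{Proof of part (b)}
Say $s\in A$ and $t\in B$, and let $S'=S\cup\{s,t\}$. Deleting two neighbors does not change the classes of the other nodes, so $\cL_{S'}$ is a minor of $\cL_S$. By \eqref{eq:L}, \eqref{eq:wegner} and Lemma \ref{lem:alpha},
\[
|\det\cL_{S'}/\det\cL_S|=|(\cL_S^{-1})_{ts}|=\OP(1).
\]
Up to sign, the reciprocal is the Schur complement
\[
\frac{y_s-y_t}{x_s-x_t}-\sum_{l\in B\setminus\{t\}}\ \sum_{k\in A\setminus\{s\}}\frac{y_s-y_l}{x_s-x_l}\,(\cL_{S'}^{-1})_{lk}\,\frac{y_k-y_t}{x_k-x_t}.
\]
We have $y_s,y_t=\OP(1)$. With $S_*=\{s,t\}$, we also have $\sum_k\rho_k^{2/3-2}\le C$. The expression is therefore $\OP(1)$ by \eqref{eq:spacing} and Lemma \ref{lem:tight}. This proves (b).

The same two formulas for $\cC$, together with $\|\cC^{-1}\|\le C$, give $|\det\cC_{S'}|\asymp|\det\cC_S|$. Any $S$ can first be replaced by a set of consecutive indices and then removed in pairs. Consequently,
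\begin{equation}\label{eq:cauchy}
|\det\cC_S|\asymp|\det\cC_\emptyset|\qquad\text{for all }S.
\end{equation}

\subsection{Proof of parts (c) and (d)}

Let plain letters refer to $\cX\setminus S$, and letters with a tilde to the set with $s,t$ also deleted. Put
\begin{equation}\label{eq:kernel}
\sK(x,x')=\sum_{r,r'}(M^{-1})_{rr'}\,x^r(x')^{r'},\qquad\text{so that}\qquad G_{kl}=\frac{\sK(x_k,x_l)}{|Q'(x_k)Q'(x_l)|^{1/2}}.
\end{equation}
The matrix $M$ consists of the moments of the signed measure $\mu=\sum_ky_k\delta_{x_k}/Q'(x_k)$. The matrix $\tilde M$ consists of those of $q\mu$, where $q(x)=(x-x_s)(x-x_t)$. Use the basis $1,(x-x_s),(x-x_s)x,\dots$ for the rows of $M$, and the analogous basis with $x_t$ for the columns. Cramer's rule then gives $\sK(x_s,x_t)=\det\tilde M/\det M$.

Let $\Delta$ denote the absolute Vandermonde product of a set of nodes, and let $\mathcal R=\prod_{k\in A,l\in B}|x_k-x_l|$. Cauchy's determinant formula reads $|\det\cC|=\Delta(A)\Delta(B)/\mathcal R$, and so $\Delta(A\cup B)=|\det\cC|\,\mathcal R^2$. Also, $M=F_A^\top HF_A$ and $(\det F_A)^2=1/\mathcal R$. By \eqref{eq:L},
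\[
(\det M)^2=\frac{(\det\cL)^2}{|\det\cC|\,\Delta(A\cup B)}.
\]
Deleting $s$ and $t$ divides $\Delta(A\cup B)$ by $|Q'(x_s)Q'(x_t)|/|x_s-x_t|$. We arrive at the exact identity
\[
G_{st}^2=\Bigl(\frac{\det\tilde\cL}{\det\cL}\Bigr)^2\,\Bigl|\frac{\det\cC}{\det\tilde\cC}\Bigr|\,\frac1{|x_s-x_t|}.
\]
Part (c) follows from this, \eqref{eq:spacing} and \eqref{eq:cauchy}.

Parts (b) and (c) give $1/G_{s,s+1}=\OP(1)$. The determinant of $M$ is affine in each $d_k$. Hence $G_{ss}=\partial_{d_s}\log|\det M|$ is a ratio of two affine functions of $d_{s+1}$. Its logarithmic derivative in $d_{s+1}$ is $-G_{s,s+1}^2/G_{ss}$. This quantity is thus a sum of at most two terms $\pm(d_{s+1}-z)^{-1}$ with $z$ independent of $d_{s+1}$, and so it is $\OP(1)$. It follows that $1/G_{ss}=\OP(1)$, which proves (d).\qed

\section{Comparison of entries and columns of the inverse}\label{sec:comp}

Our goal here is to prove Proposition \ref{prop:comp}.

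\subsection{Proof of part (a)}

Let $\tilde G=G^{\{s,t\}}$. In the notation of \eqref{eq:kernel}, we have the Christoffel formula
\[
\tilde\sK(x,x')=\frac{\sK(x,x')-\sK(x,x_t)\sK(x_s,x')/\sK(x_s,x_t)}{(x-x_s)(x'-x_t)}.
\]
Indeed, the right-hand side is a polynomial of degree at most $n-2$ in each variable. Integrating it against $p(x')q(x')\mu(dx')$ gives $p(x)$ whenever $\deg p\le n-2$, by the reproducing property of $\sK$. These properties determine $\tilde\sK$. For $k,l\notin\{s,t\}$, the formula becomes
\begin{equation}\label{eq:rankone}
\frac{G_{kt}G_{sl}}{G_{st}}=G_{kl}-\frac{x_k-x_s}{|q(x_k)|^{1/2}}\,\tilde G_{kl}\,\frac{x_l-x_t}{|q(x_l)|^{1/2}}.
\end{equation}
Let $J'=J\setminus\{s,t\}$. For $k\in J'$, put
\[
\beta_k^2=\Bigl|\frac{x_k-x_s}{x_k-x_t}\Bigr|+\Bigl|\frac{x_k-x_t}{x_k-x_s}\Bigr|,
\]
and put $\beta_k=0$ elsewhere. By \eqref{eq:spacing}, $\sum_k\beta_k^2\le C|J|\log|J|$. We take operator norms in \eqref{eq:rankone} on $J'\times J'$, and apply \eqref{eq:wegner} to both $G$ and $\tilde G$:
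\[
\frac{\|\1_{J'}Ge_s\|\,\|\1_{J'}Ge_t\|}{|G_{st}|}\le\|\1_{J'}G\1_{J'}\|+\|\beta\tilde G\beta\|=\OP(|J|\log|J|).
\]
It remains to restore the coordinates $s$ and $t$. The omitted entries are $\OP(1)$. Since $s-t$ is even, $J'$ contains a neighbor of $s$, so $1/\|\1_{J'}Ge_s\|=\OP(1)$ by Proposition \ref{prop:stab}(d). Hence $\|\1_JGe_s\|\le\OP(1)\|\1_{J'}Ge_s\|$, and likewise for $t$.\qed

\subsection{Proof of part (b)}

Let $R=G_{II}=H_I^{-1}$ and $\Gamma=[X_I,R]$. This commutator is real and antisymmetric, and it has rank at most two by \eqref{eq:rank}. So $\Gamma=\|\Gamma\|(uv^\top-vu^\top)$ with $u,v$ orthonormal, and
\[
|x_s-x_t|\,|G_{st}|=|\Gamma_{st}|\le\frac{\|\Gamma e_s\|\,\|\Gamma e_t\|}{\|\Gamma\|}\le\frac{Cm^2r_sr_t}{\|\Gamma\|_\f}.
\]
It suffices to show that
\begin{equation}\label{eq:comm}
m^2/\|\Gamma\|_\f=\OP(\log^3m).
\end{equation}

Fix $\varepsilon>0$. By Lemma \ref{lem:count}, there is $K_0$ such that for $\eta=K_0/m$, the number $\cN$ of eigenvalues of $H_I$ in $[-\eta,\eta]$ satisfies $\limsup\P(\cN\le1)\le\varepsilon$. Let $\mathsf P$ be the corresponding spectral projection, and put $\mu_{kl}=\mathsf P_{kk}\mathsf P_{ll}-\mathsf P_{kl}^2\ge0$. Then
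\[
\sum_{k\ne l}\mu_{kl}=\cN^2-\cN .
\]
We bound $\mu_{kl}$ in two ways.

First, $\mathsf P\le\eta^2R^2$, and so
\begin{equation}\label{eq:mu1}
\mu_{kl}\le\eta^4\,\Xi_{kl}^2R_{kl}^2,\qquad\text{where}\quad\Xi_{kl}=\frac{\|Re_k\wedge Re_l\|}{|R_{kl}|}\le\frac{r_kr_l}{|R_{kl}|}.
\end{equation}
By part (a), $\Xi_{kl}=\OP(m\log m)$ uniformly in $k,l$. By Jacobi's identity for complementary minors, the coordinates of $(\det H_I)\,Re_k\wedge Re_l$ are, up to sign, minors of $H_I$ without the rows $k$ and $l$. Similarly, $(\det H_I)R_{kl}$ is a minor without row $l$ and column $k$. Therefore $\Xi_{kl}$ does not depend on $d_k$ or $d_l$.

Second, $\mathsf P\le2\eta\im(H_I-i\eta)^{-1}$. Minami's estimate \cite[Lemma 2]{Min} states that the principal minor of $\im(H_I-i\eta)^{-1}$ on $\{k,l\}$, averaged over $d_k$ and $d_l$, is at most $\pi^2\|p_k\|_\infty\|p_l\|_\infty$. Hence
\begin{equation}\label{eq:mu2}
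\E\bigl[\mu_{kl}\mid(d_j)_{j\ne k,l}\bigr]\le C\eta^2 .
\end{equation}

Call a pair \emph{good} if $\Xi_{kl}\le m\log^2m$ and $|k-l|\ge m/\log m$. The expected number of other pairs is $o(m^2)$. By \eqref{eq:mu2}, their expected contribution to $\sum\mu_{kl}$ is $o(1)$. With probability at least $1-\varepsilon-o(1)$, the good pairs thus contribute at least $1$. On this event, \eqref{eq:mu1} gives
\[
1\le\eta^4m^2\log^4m\sum_{\text{good}}R_{kl}^2\le CK_0^4\,\frac{\log^6m}{m^4}\,\|\Gamma\|_\f^2 .
\]
This proves \eqref{eq:comm}.\qed

\section{Self-duality and the value of the exponent}\label{sec:exp}

In this section, we prove Proposition \ref{prop:exp}. Let $I=\{s,s+2,\dots,s+2m\}$, and let $\cW$ be the integer interval $[s-20,s+2m+20]$. Changing the means of $(d_k)_{k\in\cW}$ from $0$ to $-E$ has a likelihood ratio with second moment $e^{|\cW|E^2}=O(1)$. By Cauchy--Schwarz, events of vanishing probability keep this property. We may therefore assume that the data are admissible and that
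\begin{equation}\label{eq:iid}
(y_k)_{k\in\cW}\text{ are i.i.d.\ standard Gaussian.}
\end{equation}
This is where we use that the energy is close to zero, since $y_k$ has the alternating mean $-\sigma_kE$.

Fix an integer $L\ge3$. Put $t_0=s$ and $t_j=s+2\lfloor m^{j/L}\rfloor$ for $1\le j\le L$. Let $\mathcal S$ be the family of subsets of $\{t_0,\dots,t_L\}$ with $0$, $2$ or $4$ elements. The next lemma is the self-duality of the model.

\begin{lemma}\label{lem:dual}
Let $S$, $S'$ and $S\triangle S'$ belong to $\mathcal S$. There are data $y'$ with the same law as $y$ such that
\[
Z(S';y)-Z(S;y)=Z(S\triangle S';y')-Z(\emptyset;y')+\OP(1).
\]
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $\OP(1)$. By Proposition \ref{prop:stab}(b), we may delete or restore a pair of neighbors. We may also move a deleted index by one step. Indeed, let $S_1$ be a set of odd size that avoids $t$ and $t+1$, and let $t'$ be the first index after $t+1$ outside $S_1$. Two applications of Proposition \ref{prop:stab}(b) give
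\[
Z(S_1\cup\{t\})\approx Z(S_1\cup\{t,t+1,t'\})\approx Z(S_1\cup\{t+1\}).
\]

Let $S_2=(S\triangle S')+1$. For large $m$, this set is disjoint from $S$. Near each $t_j$, the sets $S\cup S_2$ and $S'$ have the same number of points modulo $2$. Hence $Z(S';y)\approx Z(S\cup S_2;y)$.

Let $S_0$ consist of the last $|S|$ indices of $\cW$. Choose a permutation $\pi$ of $\cX$ that fixes the complement of $\cW$, maps $S$ to $S_0$, and is increasing on $\cX\setminus S$. Put $y'_{\pi(k)}=y_k$. By \eqref{eq:iid}, $y'$ has the law of $y$. Proposition \ref{prop:stab}(a) gives
\[
Z(S\cup S_2;y)\approx Z(S_0\cup\pi S_2;y'),\qquad Z(S;y)\approx Z(S_0;y').
\]
Restore $S_0$ in pairs, and move each point of $\pi S_2$ a bounded number of steps to the corresponding point of $S\triangle S'$. The two right-hand sides become $Z(S\triangle S';y')$ and $Z(\emptyset;y')$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exp}}

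By Proposition \ref{prop:stab}(c) and \eqref{eq:wegner}, deleting two indices $t,t'$ increases $Z$ by at most $\frac12\log|t-t'|+\OP(1)$. Lemma \ref{lem:dual} with $S'=\emptyset$ turns the resulting upper bound on $Z(S)-Z(\emptyset)$ into a two-sided bound. Every sequence of parameters therefore has a subsequence along which
\[
\Bigl(\frac{Z(S)-Z(\emptyset)}{\log m}\Bigr)_{S\in\mathcal S}\ \Rightarrow\ (\zeta_S)_{S\in\mathcal S},
\]
where the $\zeta_S$ are bounded random variables. We write $\zeta_{jk}$ for $S=\{t_j,t_k\}$, and similarly for four points. Then $|\zeta_{jk}|\le\max(j,k)/(2L)$. Put $v_S=\E\zeta_S^2$. Lemma \ref{lem:dual} gives
\[
\E(\zeta_S-\zeta_{S'})^2=v_{S\triangle S'} .
\]
If real coefficients $c_j$ sum to zero, then $(\sum_jc_jz_j)^2=-\sum_{j<k}c_jc_k(z_j-z_k)^2$. For distinct labels $a,b,c,e$, and with $\zeta_\emptyset=0$, we obtain
\begin{align}
\tfrac12\E(\zeta_{ab}+\zeta_{ac}-\zeta_{bc})^2&=v_{ab}+v_{ac}-v_{bc},\label{eq:three}\\
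\tfrac12\E(\zeta_{ac}+\zeta_{be}-\zeta_{ae}-\zeta_{bc})^2&=v_{ab}+v_{ce}-v_{abce}.\label{eq:four}
\end{align}

Fix $1\le j\le L-2$. The four points $t_0,t_j,t_{j+1},t_{j+2}$ span a progression $I'$ of length $m'=\lfloor m^{(j+2)/L}\rfloor$, and their mutual distances are at least $m^{j/L}$. Let $r'_t=\|\1_{I'}Ge_t\|$. For any two of these points, Propositions \ref{prop:stab}(c) and \ref{prop:comp} give
\begin{equation}\label{eq:additive}
\begin{aligned}
\Bigl|Z(\{t,t'\})-Z(\emptyset)-\log\frac{r'_tr'_{t'}}{\sqrt{m'}}\Bigr|
&\le\frac12\log\frac{m'}{|t-t'|}+\oP(\log m)\\
&\le\Bigl(\frac1L+\oP(1)\Bigr)\log m .
\end{aligned}
\end{equation}
In the combination on the left of \eqref{eq:four}, the terms $\log(r'_tr'_{t'}/\sqrt{m'})$ cancel. That combination is thus at most $4/L$ in absolute value. Consequently, for each of the three pairings of the labels $0,j,j+1,j+2$, we have
\[
v_{abce}\le v_{ab}+v_{ce}\le v_{abce}+8/L^2 .
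\]
Put $\omega_j=v_{0j}+v_{0,j+1}-v_{j,j+1}$. Comparing two pairings, we find
\[
\omega_{j+1}-\omega_j=(v_{0,j+2}+v_{j,j+1})-(v_{0j}+v_{j+1,j+2})\le8/L^2 .
\]
Also $\omega_1\le v_{01}+v_{02}\le8/L^2$, and hence $\omega_{L-1}\le8/L$. By \eqref{eq:three},
\[
\E(\zeta_{0,L-1}+\zeta_{0L}-\zeta_{L-1,L})^2\le16/L .
\]

Now use \eqref{eq:additive} with $j=L-2$, so that $I'=I$. Before the limit is taken, the combination in the last display differs from $\log r_s^2/\log m-1/2$ by at most $3/L+\oP(1)$. Since the sequence of parameters was arbitrary, Chebyshev's inequality gives, for every $\varepsilon>0$,
\[
\limsup\P\Bigl(\Bigl|\frac{\log r_s^2}{\log m}-\frac12\Bigr|>2\varepsilon+\frac3L\Bigr)\le\frac{16}{L\varepsilon^2}.
\]
Letting $L\to\infty$ proves that $r_s^2=m^{1/2+\oP(1)}$. The same argument with left and right exchanged applies to the other endpoint $t=s+2m$.

Proposition \ref{prop:comp} now gives $|G_{st}|=m^{-1+\oP(1)}r_sr_t=m^{-1/2+\oP(1)}$. It also gives
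\[
r_sr_t\le\|\1_JGe_s\|\,r_t\le\OP(m\log m)\,|G_{st}|\le\OP(\log^4m)\,r_sr_t,
\]
which proves the assertion about $J$.\qed

\section{Universality on mesoscopic scales}\label{sec:univ}

We first prove Theorem \ref{thm:univ} for Gaussian entries, and then transfer it by the Lindeberg method.

\subsection{Gaussian entries}

Since $\sum_kY_k=\sum_j\eta^2/(\lambda_j^2+\eta^2)$, the lower bound in (a) follows from Lemma \ref{lem:count}. For $0<s<N$, we have $Y_s=\frac14(Y_s^++Y_s^-)$, where the two terms come from the two sectors. At $s=0$ and $s=N$, only the constant factor differs. Fix a sector. After replacing $2\eta$ by $\eta$, which affects no exponent, its term is
\[
\tilde Y_s=\eta^2\|(H-i\eta)^{-1}e_s\|^2=\frac{\eta^2\Phi_s}{(d_s-\operatorname{Re}\Sigma_s(i\eta))^2+\eta^2\Phi_s^2},\qquad\Phi_s=\|\phi_s(i\eta)\|^2 .
\]
Let $\E_s$ denote the expectation over $d_s$. For $u>0$, direct integration gives
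\begin{equation}\label{eq:Ybounds}
\tilde Y_s\le1/\Phi_s,\qquad\E_s\tilde Y_s\le C\eta,\qquad\E_s\bigl[\tilde Y_s\1\{\tilde Y_s<u\}\bigr]\le C\eta\sqrt{u\Phi_s},
\end{equation}
with a universal $C$. The second bound completes the proof of (a). It also shows that the indices outside the bulk contribute $O(\varepsilon_0N\eta)$ to (b).

If $Y_s<u$, then both $Y_s^\pm$ are less than $4u$. Moreover, $Y_s\le\max(Y_s^+,Y_s^-)$. It therefore suffices to prove (b) for $\tilde Y_s$, summed over the bulk indices of one class. We take $0<\varepsilon<1/2$ and write $R'(z)=(H^{(s)}-z)^{-1}$.

\subsubsection{Large values}
Let $I$ be a progression of length $\lfloor1/\eta\rfloor$ with endpoint $s$. Let $\lambda$ be uniform on $[-\eta,\eta]$ and independent of $d$. With $\phi'=\phi_s(i\eta)-e_s$, two applications of the resolvent identity give
\[
\phi_s(\lambda)-\phi_s(i\eta)=(\lambda-i\eta)R'(i\eta)\phi'+(\lambda-i\eta)^2R'(i\eta)R'(\lambda)\phi'.
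\]
The first term has norm at most $\sqrt2\|\phi'\|$. For the second, we have $\1_IR'(i\eta)R'(\lambda)\phi'=\sum_jc_j/(\lambda-\lambda'_j)$, where the $\lambda'_j$ are the eigenvalues of $H^{(s)}$ and
\[
\sum_j\|c_j\|\le\|\1_IR'(i\eta)\|_\f\,\|\phi'\| .
\]
The second bound in \eqref{eq:Ybounds}, applied to $H^{(s)}$, gives $\E\|\1_IR'(i\eta)\|_\f^2\le C|I|/\eta\le C\eta^{-2}$. By \eqref{eq:weak}, the restriction of the second term to $I$ has norm at most $\OP(1)\|\phi'\|$. Hence
\[
\|\1_I\phi_s(\lambda)\|^2\le\OP(1)\,\Phi_s .
\]
The left-hand side is $\eta^{-1/2+\oP(1)}$ by Propositions \ref{prop:stab}(d) and \ref{prop:exp}. Since $\Phi_s$ does not depend on $d_s$, we conclude from \eqref{eq:Ybounds} that
\[
\E\bigl[\tilde Y_s\1\{\tilde Y_s>\eta^{1/2-\varepsilon}\}\bigr]\le C\eta\,\P(\Phi_s<\eta^{-1/2+\varepsilon})=o(\eta).
\]

\subsubsection{Small values}
Let $m=\lfloor\eta^{-1-\varepsilon}\rfloor$, and let $I_s$ consist of the indices in the class of $s$ within distance $2m$ of $s$. We bound the parts of $\phi_s(i\eta)$ inside and outside $I_s$ separately.

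Let $\lambda$ now be Cauchy distributed with scale $\eta$, independent of $d$. Then $|\lambda|\le m^{-1/2}$ with probability tending to one. By Propositions \ref{prop:stab}(d) and \ref{prop:exp},
\[
\frac{\log\|\1_{I_s}\phi_s(\lambda)\|^2}{\log m}\to\frac12\qquad\text{in probability.}
\]
These variables are nonnegative. The column $g$ in \eqref{eq:schur} satisfies $\E\|g\|^2\le2$, because $U$ is orthogonal. So \eqref{eq:weak} gives $\P(\|\1_{I_s}\phi_s(\lambda)\|>1+u)\le C\sqrt m/(\eta u)$, and the convergence holds in $L^1$. The function $\phi_s$ is rational and bounded at infinity, and all its poles are real. By the Poisson--Jensen inequality,
\[
\log\|\1_{I_s}\phi_s(i\eta)\|^2\le\E\bigl[\log\|\1_{I_s}\phi_s(\lambda)\|^2\mid d\bigr]=(\tfrac12+\oP(1))\log m .
\]
Hence the event $\mathcal A_s=\{\|\1_{I_s}\phi_s(i\eta)\|^2>\eta^{-1/2-\varepsilon}\}$ has probability $o(1)$. It is independent of $d_s$, and so $\E[\tilde Y_s\1_{\mathcal A_s}]=o(\eta)$.

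For the outer part, let $R=(H-i\eta)^{-1}$. The diagonal matrix $(\cos r\theta_k)_k$ is a polynomial of degree $r$ in $X$. By \eqref{eq:rank}, its commutator with $R$ has rank at most $2r$, and its norm is at most $2/\eta$. Thus
\[
\sum_{k,l}|R_{kl}|^2(\cos r\theta_k-\cos r\theta_l)^2\le8r/\eta^2 .
\]
Average this over $1\le r\le r_0=\lceil8N/m\rceil$. The function $f(\theta)=r_0^{-1}\sum_{r=1}^{r_0}\cos r\theta$ is bounded in absolute value by $1$ and by $1/(r_0|\sin(\theta/2)|)$. If $s$ is in the bulk and $|k-s|>2m$, the averaged weight is
\[
1+\tfrac12f(2\theta_k)+\tfrac12f(2\theta_s)-f(\theta_k-\theta_s)-f(\theta_k+\theta_s)\ge\tfrac12-\tfrac1{16}-o(1).
\]
Let $\mathcal B_s$ be the event that $\|\1_{I_s}\phi_s(i\eta)\|^2<\Phi_s/2$. Since $Re_s$ is a multiple of $\phi_s(i\eta)$, we obtain
\[
\sum_{s\text{ in the bulk}}\tilde Y_s\1_{\mathcal B_s}\le2\eta^2\sum_{s\text{ in the bulk}}\ \sum_{|k-s|>2m}|R_{ks}|^2\le\frac{CN}m=o(N\eta).
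\]
Outside $\mathcal A_s\cup\mathcal B_s$, we have $\Phi_s\le2\eta^{-1/2-\varepsilon}$. There the last bound in \eqref{eq:Ybounds}, with $u=\eta^{1/2+2\varepsilon}$, is $o(\eta)$. Altogether,
\[
\E\sum_{s\text{ in the bulk}}\tilde Y_s\1\{\tilde Y_s<\eta^{1/2+2\varepsilon}\}=o(N\eta).
\]
As $\varepsilon$ and $\varepsilon_0$ are arbitrary, Theorem \ref{thm:univ} holds for Gaussian entries.

\subsection{General entries}\label{sec:lind}

We use the Lindeberg replacement argument, as in \cite{Cha}. Put $\delta_0=N^{-1/2}\eta^{-1}$. Suppose that a smooth function $\Psi$ of $a_0,\dots,a_{N-1}$ satisfies $|\partial_j^r\Psi|\le b\delta_0^r$ for all $j$ and $r=2,3$. Its second-order Taylor remainder in $a_j$ is at most
\[
b\min(|\delta_0a_j|^2,|\delta_0a_j|^3)\le b|\delta_0a_j|^{2+\kappa}.
\]
Replacing the entries one at a time by standard Gaussians therefore changes $\E\Psi$ by at most
\begin{equation}\label{eq:lind}
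CbN\delta_0^{2+\kappa}\le CbN^{-\kappa/2}\eta^{-3}\le Cb\eta^4 .
\end{equation}

We have $Y_k=\eta\im\langle f_k,(T_N-i\eta)^{-1}f_k\rangle$ for a deterministic vector $f_k$ of norm at most one. Since $\|\partial_jT_N\|\le CN^{-1/2}$, it follows that $|\partial_j^rY_k|\le C\delta_0^r$ for $r\le3$.

Taking $\Psi=Y_k$ in \eqref{eq:lind} gives $\E Y_k\le C\eta$. Next take $\Psi=\varphi((N\eta)^{-1}\sum_kY_k)$ for a fixed smooth cutoff $\varphi$. Then $b=O(\eta^{-3})$, so the error tends to zero, and the Gaussian lower bound on $\sum_kY_k$ carries over. This proves (a).

For (b), let $\varepsilon<1/2$. Choose a smooth $\varphi$, with first three derivatives $O(\eta^{-2})$, such that for $0\le t\le1$,
\[
t\,\1\{t\notin[\eta^{1/2+\varepsilon},\eta^{1/2-\varepsilon}]\}\le\varphi(t)\le t\,\1\{t\notin[\eta^{1/2+\varepsilon/2},\eta^{1/2-\varepsilon/2}]\}.
\]
For $\Psi=\varphi(Y_k)$, the error in \eqref{eq:lind} is $O(\eta^2)$. Summing over $k$ and using the Gaussian case proves (b).\qed

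\subsection{Proof of Corollary \ref{cor}}

Take $\eta=N^{-\kappa/14}$, and put $c_j=\eta^2/(\lambda_j^2+\eta^2)\le1$. By Theorem \ref{thm:univ}(a), $\sum_jc_j$ is of order $N\eta$. The same statement at the scale $\eta'=\eta\log N$ gives
\[
\sum_{|\lambda_j|>\eta'}c_j\le\frac{2}{\log^2N}\sum_j\frac{\eta'^2}{\lambda_j^2+\eta'^2}=\oP(N\eta).
\]
Let $\mathcal H=\{k:Y_k>N^{-\kappa/29}\}$. By Theorem \ref{thm:univ}(b),
\[
\sum_jc_jw_j(\mathcal H)=\sum_{k\in\mathcal H}Y_k=\oP(N\eta).
\]
Hence the indices $j$ with $|\lambda_j|\le\eta'$ and $w_j(\mathcal H)\le\delta/2$ carry a proportion $1-\oP(1)$ of $\sum_jc_j$. With probability tending to one, there are at least $N^{1-\kappa/13}$ of them. For such an index and $k\notin\mathcal H$,
\[
w_j(k)\le Y_k/c_j\le(1+\log^2N)N^{-\kappa/29}.
\]
Every set of at most $N^{\kappa/30}$ frequencies therefore has $w_j$-mass at most $\delta/2+o(1)$.\qed

\end{document}
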